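\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbf A}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\p}{\partial}
\newcommand{\CCC}{\textup{\textbf{(CCC)}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Observability on Veech surfaces]{The cylinder condition for the observability of electromagnetic Schr\"odinger operators on Veech surfaces and lattice polygons}
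\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on flat surfaces with cone points and Aharonov--Bohm fluxes. On a Veech surface, we prove that it is observable in arbitrarily small time from any open set that meets every maximal cylinder of closed geodesics. The set may stay away from the singularities and may miss many geodesics. For almost every flux the condition is also necessary. We further show that all quantum limits are absolutely continuous. The positive results apply to lattice billiards, such as the regular polygons and the L-shaped membrane. The main ingredient is an estimate showing that waves do not concentrate along saddle connections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a compact connected translation surface, and let $\Sigma\subset S$ be a nonempty finite set containing its cone points. Thus $S^\circ=S\setminus\Sigma$ has local Euclidean coordinates $z=(x,y)$ which differ by translations. We consider
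\begin{equation}\label{eq:S}
\begin{cases}
i\p_tu=H_{\A,V}u&\text{in }(0,+\infty)\times S,\\
u(0,\cdot)=u_0&\text{in }S,
\end{cases}
\qquad H_{\A,V}=\Big(\frac1i\nabla-\A\Big)^2+V,
\end{equation}
under the standing assumption
\[
V\in C^0(S,\R),\qquad \A\text{ is a smooth real closed one-form on }S^\circ.
\]
The magnetic field is therefore a sum of Aharonov--Bohm fluxes placed at the points of $\Sigma$. The case $\A=0$ is included. Up to gauge, $\A$ is determined by its class in the torus $\J=H^1(S^\circ;\R)/H^1(S^\circ;2\pi\Z)$.

We take the Friedrichs realization of $H_{\A,V}$. Since points have zero capacity, its form domain is
\[
H^1_\A=\{u\in L^2(S):(\nabla-i\A)u\in L^2(S^\circ)\},
\]
and $C_c^\infty(S^\circ)$ is dense in this space. The resolvent is compact. Two examples should be kept in mind: a flat torus pierced by flux tubes, and the surface obtained by unfolding a rational polygon.

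\begin{definition}
Let $T>0$ and let $\omega\subset S$ be open and nonempty. Equation \eqref{eq:S} is observable from $\omega$ at time $T$ if, for some constant $C$,
\begin{equation}\label{eq:obs}
\|u_0\|_{L^2(S)}^2\le C\int_0^T\!\!\int_\omega|e^{-itH_{\A,V}}u_0|^2\,dz\,dt\qquad\forall u_0\in L^2(S).
\end{equation}
\end{definition}

\textbf{Brief state of the art.} On a smooth compact manifold, observability holds as soon as every geodesic meets $\omega$ \cite{Leb92}. This is the Geometric Control Condition (GCC) of \cite{BLR92}. On a flat torus without magnetic field, any nonempty open set suffices \cite{Jaf90,BZ12,AM14}; see \cite{BZ25} for rough settings. Le Balc'h, Niu and Sun \cite{LNS25} found that a smooth magnetic field on $\T^2$ destroys this property. They gave a sufficient and almost necessary condition: in each periodic direction, the projection of $\omega$ should contain the critical points of the averaged magnetic potential.

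Much less is known when the flat geometry has singularities, because waves are then diffracted. Building on \cite{BZ05}, Hassell, Hillairet and Marzuola \cite{HHM09} proved that the eigenfunctions of a polygon have a uniformly positive mass in any neighborhood of the set of all vertices. See \cite{CGM20} for polyhedra. These arguments avoid diffraction by observing the places where it occurs. To our knowledge, no condition weaker than geometric control was available for general solutions observed away from the singularities. In the other direction, Bogomolny and Schmit \cite{BS04} predicted that repeated diffraction confines some waves, called superscars, to a single cylinder of periodic orbits. Quasimodes of growing spectral width related to this prediction are constructed in \cite{FU18}.

We give the geometric condition for observability on Veech surfaces.

\subsection{The Cylinder Control Condition}

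A \emph{saddle connection} is a geodesic segment with endpoints in $\Sigma$ and interior in $S^\circ$. A \emph{cylinder} is a maximal open annulus in $S^\circ$ filled by parallel closed geodesics. A direction is \emph{periodic} if $S$ is a finite union of cylinders and saddle connections in that direction.

The pair $(S,\Sigma)$ is a \emph{Veech surface} if the derivatives of its orientation-preserving affine automorphisms preserving $\Sigma$ form a lattice in $SL_2(\R)$. We use the Veech dichotomy \cite{Vee89,MT02} in the following form.
\begin{itemize}
\item Each direction of a saddle connection is periodic. There are countably many such directions.
\item In any other direction, each infinite half-orbit is dense and the flow is uniquely ergodic.
\end{itemize}

\begin{definition}[\textbf{CCC}]
An open set $\omega\subset S$ satisfies the Cylinder Control Condition \CCC\ if it intersects every cylinder.
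\end{definition}

While (GCC) concerns all the geodesics of a cylinder, \CCC\ asks for only one of them to meet $\omega$. It imposes nothing on saddle connections.

\subsection{Observability estimates}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(S,\Sigma)$ be a Veech surface and let $\omega$ satisfy \CCC. Then \eqref{eq:obs} holds for all $\A$, $V$ and $T>0$.
\end{theorem}

In particular, every eigenfunction $\phi$ satisfies $\|\phi\|_{L^2(S)}\le C\|\phi\|_{L^2(\omega)}$, with $C$ independent of the eigenvalue. The second result describes the quantum limits. These are the weak limits of $|\phi_n|^2dz$, where the $\phi_n$ are normalized eigenfunctions with eigenvalues tending to infinity.

\begin{theorem}\label{thm:ql}
On a Veech surface, every quantum limit of $H_{\A,V}$ is absolutely continuous. Its density has the form $c+\sum_{\mathcal C}\rho_{\mathcal C}$, where $c\ge0$ is a constant and the sum runs over all cylinders. Each $\rho_{\mathcal C}\ge0$ is integrable, vanishes outside $\mathcal C$, and is constant on each closed geodesic of $\mathcal C$.
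\end{theorem}

The third result shows that \CCC\ is the right condition. It produces superscars whose spectral width tends to zero.

\begin{theorem}\label{thm:optimal}
Let $(S,\Sigma)$ be a Veech surface and fix $V$. For almost every $[\A]\in\J$ and every cylinder $\mathcal C$ that is not dense in $S$, there are $E_n\in\R$ and $v_n\in D(H_{\A,V})$ with
\[
\|v_n\|_{L^2(S)}=1,\qquad\|(H_{\A,V}-E_n)v_n\|_{L^2(S)}\to0,\qquad\|v_n\|_{L^2(S\setminus\mathcal C)}\to0.
\]
For these $\A$ and any nonempty open set $\omega$, the following are equivalent:
\begin{enumerate}
\item \eqref{eq:obs} holds for some $T>0$;
\item \eqref{eq:obs} holds for every $T>0$;
\item $\omega$ satisfies \CCC.
\end{enumerate}
\end{theorem}

A rational polygon $\Omega$ is a \emph{lattice polygon} if its unfolding $S$ is a Veech surface. Here $\Sigma$ is the set of cone points, or a single point if there are none. Examples include all regular polygons \cite{Vee92}, the L-shaped tables of \cite{McM03}, and all polygons made of cells of a square grid \cite{GJ00}. We say that $\omega\subset\Omega$ satisfies \CCC\ if its preimage in $S$ does.

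\begin{corollary}\label{cor:polygon}
Let $\Omega$ be a lattice polygon and $V\in C^0(\overline\Omega,\R)$. Consider $-\Delta+V$ with Dirichlet or Neumann boundary conditions. The Schr\"odinger equation is observable at every time $T>0$ from every open set satisfying \CCC, and all quantum limits are absolutely continuous.
\end{corollary}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:ql} hold for every flux, but necessity is proved only for almost every flux. We do not prove it for $\A=0$, and hence not for polygons. We do not treat translation surfaces that are not Veech.
\end{remark}

\textbf{Two examples.} First take $S=\R^2/(2\pi\Z)^2$ and let $\Sigma$ be a finite set of points with coordinates in $2\pi\Q$. This is a singular counterpart of the setting of \cite{LNS25}. The averaged magnetic potential is constant on each cylinder, so that every point is critical. The condition of \cite{LNS25} would require the projection of $\omega$ to contain all these plateaus, whereas it is enough to meet each of them. For instance, let $\Sigma=\{(0,0),(0,\pi)\}$. Each periodic direction has either one cylinder, or two cylinders exchanged by $z\mapsto-z$. Hence any nonempty open set invariant under $z\mapsto-z$ observes the equation. For almost every $\A$, the strip $\{0<y<\pi\}$ does not.

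Next let $\Omega$ be made of unit squares. Choose any nonempty open subset of one square, and let $\omega$ be the union of its successive reflections in all the squares. The unfolding covers $\R^2/(2\Z)^2$, with branching only over integer points. In a primitive direction $(p,q)$, each cylinder covers one of the two annuli on which $qx-py\notin\Z$. These annuli are exchanged by $z\mapsto-z$, so $\omega$ satisfies \CCC. Thus the L-shaped membrane is observable from three arbitrarily small discs.

\subsection{Control of the Schr\"odinger equation}

The usual duality between observability and controllability gives the following consequence of Theorem~\ref{thm:main}.

\begin{theorem}
Under the assumptions of Theorem~\ref{thm:main}, let $T>0$ and $\psi_0,\psi_1\in L^2(S)$. There is $g\in L^2((0,T)\times\omega)$ such that the solution of $i\p_t\psi=H_{\A,V}\psi+\mathbf 1_\omega g$ with $\psi(0)=\psi_0$ satisfies $\psi(T)=\psi_1$.
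\end{theorem}

\subsection{The role of the singularities and the strategy of the proof}

Inside a cylinder one can separate variables, and we follow the method used on tori in \cite{BZ05,BZ12,AM14}. It gives no information near the boundary of the cylinder. At frequency $\lambda$, a horizontal cylinder carries evanescent modes $e^{ikx-\kappa y}$ with $\kappa^2=k^2-\lambda^2$. A priori, these could combine into a wave guided by the saddle connections. For $1\ll\kappa\ll\lambda^{1/2}$, such a wave would radiate too little to be detected by a propagation theorem.

Section~\ref{sec:edge} rules this out without a parametrix at the singularities. The evanescent modes on each side of a saddle connection define a holomorphic function in a half-plane. The transmission conditions and a blow-up argument then control all of them, except possibly one mode per cylinder. The remaining modes are controlled through an arithmetic property of Veech surfaces, which we derive from a theorem of M\"oller \cite{Mol06}.

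For Theorem~\ref{thm:optimal}, we view the confinement to a cylinder as a large drift limit, as in \cite{BHN05}. The limit is easy to compute when the drift parameter is complex. We return to real parameters by analyticity, an idea borrowed from the work of Exner and Ichinose on the quantum Zeno effect \cite{EI05}.

\subsection{Related results on quantum limits}

On flat tori, absolute continuity of quantum limits is due to Bourgain, see \cite{Jak97}, and to Anantharaman and Maci\`a \cite{AM14} in the presence of a potential. For rational polygons, Marklof and Rudnick \cite{MR12} proved that a subsequence of eigenfunctions of density one equidistributes in position. Theorem~\ref{thm:ql} applies to all subsequences. In particular, no subsequence places positive mass on a periodic orbit, a diagonal or a vertex of a lattice polygon.

\section{Separation of variables in a periodic direction}\label{sec:sep}

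From now on $(S,\Sigma)$ is a Veech surface. In this section and the next, we fix a periodic direction and rotate it to be horizontal.

\subsection{The singular graph}

Let $\G$ be the graph with vertex set $\Sigma$ whose edges are the open horizontal saddle connections. Each horizontal cylinder has two \emph{boundary circles}, which are closed paths in $\G$. Each edge lies on two circles, one on each side of it.

For a circle $b$, let $L_b$ be its length and $h_b$ the height of its cylinder. In that cylinder, $y$ denotes the distance to $b$. We put $\mathcal C_b=\{0\le y<h_b/2\}$.

Given a connected component $\G_0$ of $\G$, let $\B$ be the set of circles contained in it. Put $U=\bigcup_{b\in\B}\mathcal C_b$ and $U^\circ=U\setminus\Sigma$. The set $U$ retracts vertically onto $\G_0$. Any two circles of $\B$ are joined by a chain in which consecutive circles share an edge. The following lemma is proved in Appendix~\ref{app:rat}.

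\begin{lemma}\label{lem:rat}
For every $\gamma\in H_1(\G_0;\Z)$, we have $\int_\gamma dx\in\sum_{b\in\B}\Q L_b$.
\end{lemma}

\subsection{Fourier modes}

Let $\lambda\ge1$ and $u\in D(H_{\A,0})$, and assume
\begin{equation}\label{eq:norm}
\|u\|_{L^2}+\|f\|_{L^2}\le1,\qquad f=(H_{\A,0}-\lambda^2)u.
\end{equation}
All constants below are independent of $u$ and $\lambda$. Unroll the cylinder bounded by $b$, and write $\A=d\phi$ on it. Then
\[
u=e^{i\phi}\sum_{k\in\mathcal K_b}u_k(y)e^{ikx},\qquad -u_k''+(k^2-\lambda^2)u_k=f_k\ \text{ on }(0,h_b),
\]
where $\mathcal K_b$ is a coset of $\frac{2\pi}{L_b}\Z$ in $\R$. Omitting the index $b$, we set
\[
p_k=u_k(0),\qquad q_k=u_k'(0),\qquad m_k=\|u_k\|_{L^2}+\|f_k\|_{L^2},\qquad\nu_k=k-\lambda.
\]
Thus $\sum m_k^2\le C$. We call the mode $k$ \emph{evanescent} if $k^2-\lambda^2\ge1$, and then put $\kappa_k=(k^2-\lambda^2)^{1/2}$.

\begin{lemma}\label{lem:ode}
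Let $0\le y\le h_b/2$.
\begin{enumerate}
\item If $k$ is not evanescent, then $|u_k(y)|\le Cm_k$ and $|q_k|\le C(1+|k^2-\lambda^2|^{1/2})m_k$.
\item If $k$ is evanescent, then
\[
|q_k+\kappa_kp_k|\le Cm_k,\qquad|u_k(y)-p_ke^{-\kappa_ky}|\le Cm_k,\qquad|p_k|\le C\kappa_k^{1/2}m_k.
\]
\item $\sum_b\sum_{k\ \mathrm{evanescent}}\kappa_k|p_k|^2\le C\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The solution with source $f_k$ and zero Cauchy data is bounded in $C^1$ by $C\|f_k\|_{L^2}$. A homogeneous solution $v$ satisfies
\[
|v|+(1+|k^2-\lambda^2|^{1/2})^{-1}|v'|\le C\|v\|_{L^2}.
\]

(ii) The function $g=u_k'+\kappa_ku_k$ solves $g'-\kappa_kg=-f_k$. Take a smooth $\chi$ equal to $1$ on $[0,3h_b/4]$ and to $0$ near $h_b$. Then
\[
g(y)=\int_y^{h_b}e^{-\kappa_k(s-y)}\big(\chi f_k-(2\kappa_k\chi'-\chi'')u_k\big)\,ds=O(m_k).
\]
This gives the first estimate. Integrating $u_k'+\kappa_ku_k=g$ gives the second. The third follows by taking $L^2$ norms in the second.

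(iii) We have $\|(\nabla-i\A)u\|^2-\lambda^2\|u\|^2=\langle f,u\rangle$. Expand both sides in modes and integrate by parts in $y$. This yields
\[
\sum_bL_b\sum_kq_k\overline{p_k}=0.
\]
By (i), the modes that are not evanescent contribute $O(\lambda)$. For the others, (ii) gives $-\Re(q_k\overline{p_k})\ge\frac12\kappa_k|p_k|^2-Cm_k^2$.
\end{proof}

Put $a_k=p_k$ if $k$ is positive and evanescent, and $a_k=0$ otherwise. When $a_k\neq0$ we have $\nu_k>0$.

\begin{lemma}\label{lem:rem}
For all $k\in\mathcal K_b$,
\[
|p_k-a_k|+\big|(2\lambda)^{-1/2}q_k+|\nu_k|^{1/2}a_k\big|\le C(1+|\nu_k|)^{3/2}.
\]
\end{lemma}

\begin{proof}
If $k$ is not evanescent, use Lemma~\ref{lem:ode}(i) and $|k^2-\lambda^2|\le3\lambda|\nu_k|$.

If $k$ is evanescent, Lemma~\ref{lem:ode} gives $|p_k|\le C\lambda^{1/2}$ and $|q_k|\le C(\lambda\kappa_k)^{1/2}$. For $k<0$ this is enough, since $|\nu_k|\ge\max(\lambda,\kappa_k)$. For $k>0$ we use $q_k=-\kappa_kp_k+O(1)$ and
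\[
0\le(2\lambda)^{-1/2}\kappa_k-\nu_k^{1/2}\le\frac{\nu_k^{3/2}}{4\lambda}.\qedhere
\]
\end{proof}

Finally, $u$ is locally $H^2$ on $S^\circ$. Suppose that $b$ and $b'$ share an edge $e$, and choose $x$ and $\phi$ on the two cylinders so that they agree along $e$. With primes for the coefficients of $b'$, we obtain the transmission conditions
\begin{equation}\label{eq:trans}
\sum p_ke^{ikx}=\sum p'_ke^{ikx},\qquad\sum q_ke^{ikx}=-\sum q'_ke^{ikx}\qquad\text{in }\mathcal D'(e).
\end{equation}

\section{Non-concentration on the saddle connections}\label{sec:edge}

Let $\G^\delta$ be the $\delta$-neighborhood of $\G$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:edge}
There is $C>0$ such that, for all $E\in\R$, $\delta\in(0,1)$ and $u\in D(H_{\A,V})$,
\begin{equation}\label{eq:edge}
\|u\|_{L^2(\G^\delta)}\le C\delta^{1/16}\big(\|u\|_{L^2(S)}+\|(H_{\A,V}-E)u\|_{L^2(S)}\big).
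\end{equation}
\end{proposition}

It rests on a bound for the traces which is uniform in $\lambda$.

\begin{proposition}\label{prop:trace}
Under \eqref{eq:norm}, every evanescent mode satisfies $|p_k|\le C(1+|k|-\lambda)^3$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:edge} from Proposition~\ref{prop:trace}]
Since $V$ is bounded, we may take $V=0$. We may also take $\delta$ small and normalize the bracket in \eqref{eq:edge} to be $1$. If $E\le1$, then $u$ is bounded in $H^1_\A$, and the one-dimensional Sobolev inequality in $y$ bounds the left side by $C\delta^{1/2}$.

If $E=\lambda^2\ge1$, Lemma~\ref{lem:ode} gives
\[
\|u\|_{L^2(\G^\delta)}^2\le C\delta+C\sum_b\sum_{k\ \mathrm{evanescent}}|p_k|^2\min(\delta,\kappa_k^{-1}).
\]
Let $J\ge1$. By Proposition~\ref{prop:trace}, the modes with $|k|-\lambda\le J$ contribute at most $C\delta J^7$. The other modes have $\kappa_k^2\ge2\lambda J$, so they contribute at most $C/J$ by Lemma~\ref{lem:ode}(iii). We choose $J=\delta^{-1/8}$.
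\end{proof}

We now prove Proposition~\ref{prop:trace}. The case $k<0$ follows from the case $k>0$ by reversing the $x$ axis. We treat $k>0$ and fix a component $\G_0$.

\subsection{Holomorphic extension}

In this section $z$ is a complex variable. For $b\in\B$ and $\Im z>0$, set
\[
F_b(z)=\sum_{k\in\mathcal K_b}a_ke^{i\nu_kz},\qquad N=\max_{b\in\B}\ \sup_{0<\Im z\le1}(\Im z)^3|F_b(z)|.
\]
By Lemma~\ref{lem:ode}(iii), $N$ is finite. Changing $\phi$ or the origin of $x$ only translates $F_b$ and multiplies it by a constant of modulus one. Averaging $F_be^{-i\nu_kz}$ over a period on the line $\Im z=(1+\nu_k)^{-1}$, we get
\begin{equation}\label{eq:ak}
|a_k|\le CN(1+|\nu_k|)^3.
\end{equation}
It is therefore enough to show that $N$ is bounded. Using \eqref{eq:ak} when $\Im z\ge1$, we also get
\begin{equation}\label{eq:Fb}
|F_b(z)|\le CN\big(1+(\Im z)^{-3}\big),\qquad\Im z>0.
\end{equation}

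We argue by contradiction and consider a sequence of pairs $(u,\lambda)$ satisfying \eqref{eq:norm} with $N\to\infty$. We omit the index of the sequence and extract subsequences freely.

For holomorphic functions obeying a bound of the form \eqref{eq:Fb}, define
\[
\Lambda F(z)=\frac1{2\sqrt\pi}\int_0^\infty\frac{F(z)-F(z+it)}{t^{3/2}}\,dt.
\]
Then $\Lambda e^{i\nu z}=\nu^{1/2}e^{i\nu z}$ for $\nu\ge0$.

\begin{lemma}\label{lem:limit}
Let $d\in(0,1]$ depend on the index of the sequence, and let $I$ be a fixed open interval. Suppose that $b,b'\in\B$ share an edge $e$. Take coordinates as in \eqref{eq:trans}, and suppose that $dI\subset e$. Set
\[
\Phi(z)=N^{-1}d^3F_b(dz),\qquad\widetilde\Phi(z)=N^{-1}d^3F_{b'}(dz).
\]
Along a subsequence, $\Phi$ and $\widetilde\Phi$ converge locally uniformly in the upper half-plane to the same function $\Phi_\infty$, and $\Lambda\Phi_\infty=0$.
\end{lemma}

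\begin{proof}
By \eqref{eq:Fb},
\begin{equation}\label{eq:Phi}
|\Phi(z)|+|\widetilde\Phi(z)|\le C\big(d^3+(\Im z)^{-3}\big).
\end{equation}
We extract locally uniform limits $\Phi_\infty$ and $\widetilde\Phi_\infty$. By the Cauchy estimates and dominated convergence, $\Lambda\Phi$ and $\Lambda\widetilde\Phi$ are $O(1+(\Im z)^{-7/2})$ and converge locally uniformly to $\Lambda\Phi_\infty$ and $\Lambda\widetilde\Phi_\infty$. Because these polynomial bounds are uniform, the boundary values of all four functions converge in $\mathcal D'(\R)$, see \cite[\S3.1]{Hor}.

Let $\beta\in C_c^\infty(I)$. Test \eqref{eq:trans} against $d^{-1}\beta(x/d)e^{-i\lambda x}$, after dividing the second identity by $(2\lambda)^{1/2}$. The remainders of Lemma~\ref{lem:rem} contribute at most
\[
C\sum_k(1+|\nu_k|)^{3/2}|\widehat\beta(-d\nu_k)|\le Cd^{-5/2}.
\]
Since $\Lambda\Phi(z)=N^{-1}d^{7/2}(\Lambda F_b)(dz)$, we obtain
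\[
\langle\Phi-\widetilde\Phi,\beta\rangle=O(d^{1/2}/N),\qquad\langle\Lambda\Phi+\Lambda\widetilde\Phi,\beta\rangle=O(d/N).
\]
Hence the boundary values of $\Phi_\infty-\widetilde\Phi_\infty$ and of $\Lambda\Phi_\infty+\Lambda\widetilde\Phi_\infty$ vanish on $I$. A holomorphic function of tempered growth with this property is identically zero \cite[\S3.1]{Hor}. Thus $\Phi_\infty=\widetilde\Phi_\infty$ and $2\Lambda\Phi_\infty=0$.
\end{proof}

The interval $I$ may end at a vertex. This is why no local analysis of the singularities is needed.

\subsection{Exclusion of the small scales}

Choose a circle $b$ and a point $z_*$ with $d=\Im z_*\le1$ and $d^3|F_b(z_*)|\ge N/2$. Move the origin so that $\Re z_*=0$. If $2\ell$ is the length of the shortest edge, one of the intervals $(0,\ell)$ and $(-\ell,0)$ lies in an edge. So Lemma~\ref{lem:limit} applies, and $|\Phi_\infty(i)|\ge1/2$.

Suppose that $d\to0$. Then $\Phi_\infty(it)\to0$ as $t\to\infty$, by \eqref{eq:Phi}. For a suitable constant $c$, the function $t\mapsto\Re(c\,\Phi_\infty(it))$ has a positive maximum over $[1,\infty)$, attained at some $t_0$. The formula defining $\Lambda$ gives $\Re(c\,\Lambda\Phi_\infty(it_0))>0$, a contradiction. Hence $d$ is bounded below, and $F_b/N$ has a nonzero limit.

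\subsection{Reduction to the threshold modes}

Apply Lemma~\ref{lem:limit} with $d=1$ on every edge of $\G_0$. By \eqref{eq:ak}, each limit of $F_b/N$ is a series $\sum c_\nu e^{i\nu z}$ over nonnegative frequencies $\nu$ in a coset of $\frac{2\pi}{L_b}\Z$. It is annihilated by $\Lambda$, so it is constant. The constants on the two sides of an edge agree, and one of them is nonzero. By connectedness, all of them are nonzero.

Consequently, each $b\in\B$ has an evanescent mode $k_b>0$ such that
\[
0<\nu_{k_b}\to0,\qquad|p_{k_b}|/N\to c_0>0.
\]
The function $\pi_b=p_{k_b}e^{i\phi+ik_bx}$ on $\mathcal C_b\setminus\Sigma$ satisfies
\begin{equation}\label{eq:pi}
d\pi_b=i(\A+k_b\,dx)\pi_b,\qquad\pi_b/\pi_{b'}\to1\ \text{ uniformly on any edge shared by }b,b'.
\end{equation}
Put $\nu_*=\max_b\nu_{k_b}$ and $\kappa_*=\max_b\kappa_{k_b}$. Then
\begin{equation}\label{eq:kstar}
\nu_*\to0,\qquad\kappa_*\ge\max\big(1,(2\lambda\nu_*)^{1/2}\big).
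\end{equation}

\begin{lemma}\label{lem:w}
Far enough along the sequence, there is a smooth function $w$ of modulus one on $U^\circ$ with the following properties. The gradient $(\nabla-i\A)w$ is bounded. On each $\mathcal C_b$ we have $w=e^{i\phi}\sum w_ke^{ikx}$, with constant coefficients satisfying
\begin{equation}\label{eq:wk}
|w_k|\le C\nu_*(1+|\nu_k|)^{-5}\qquad(k\ne k_b).
\end{equation}
The numbers $p_{k_b}\overline{w_{k_b}}/N$, for $b\in\B$, converge to a common nonzero limit.
\end{lemma}

\begin{proof}
Take a loop $\gamma$ in $U^\circ$ and cut it where it crosses the edges. By \eqref{eq:pi}, the integral $\int_\gamma(\A+\lambda\,dx)$ tends to $0$ modulo $2\pi$. Choosing small representatives on a basis, we get homomorphisms $\theta:H_1(U^\circ;\Z)\to\R$ such that
\[
\theta(\gamma)\to0,\qquad\theta(\gamma)\equiv-\int_\gamma(\A+\lambda\,dx)\pmod{2\pi}.
\]
Identify $b$ with the core curve of $\mathcal C_b$, oriented by $x$. Since $\pi_b$ is single-valued, eventually $\theta(b)=\nu_{k_b}L_b$.

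If $\int_\gamma dx=0$, the class of $\theta(\gamma)$ modulo $2\pi$ does not depend on the index of the sequence. Hence eventually $\theta(\gamma)=0$. This applies to the loops around the vertices, so $\theta$ factors through $H_1(U;\Z)=H_1(\G_0;\Z)$. Moreover, by Lemma~\ref{lem:rat}, a nonzero multiple of any class $\gamma$ is an integer combination of the circles $b$ plus a class with zero period. It follows that $\theta(\gamma)=O(\nu_*)$ for each fixed $\gamma$.

We can therefore represent $\theta$ by a form $\Theta=\sum_e\theta_e\rho_e(x)\,dx$ with $\theta_e=O(\nu_*)$. Here $\rho_e$ is a fixed bump function supported in the edge $e$, extended vertically to $U$. The closed form $\A+\lambda\,dx+\Theta$ has periods in $2\pi\Z$, and we define
\[
w=\exp\Big(i\int(\A+\lambda\,dx+\Theta)\Big).
\]
On $\mathcal C_b$, the function $e^{-i\phi-ik_bx}w$ is smooth, periodic in $x$ and independent of $y$. It differs from a constant of modulus one by $O(\nu_*)$ in $C^5$. This proves \eqref{eq:wk}, and shows that
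\[
\pi_b/w=p_{k_b}\overline{w_{k_b}}\,(1+O(\nu_*))\quad\text{on }\mathcal C_b\setminus\Sigma.
\]
The last assertion now follows from \eqref{eq:pi} and connectedness.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:trace}}

Let $\chi$ be a function of the distance to $\G_0$, smooth, equal to $1$ near $\G_0$ and compactly supported in $U$. Then $\chi w\in H^1_\A$. We test the equation $(H_{\A,0}-\lambda^2)u=f$ against $\chi w$ and integrate by parts in each mode. This gives
\begin{equation}\label{eq:kirchhoff}
\sum_{b\in\B}L_b\sum_{k\in\mathcal K_b}q_k\overline{w_k}=0.
\end{equation}
By Lemma~\ref{lem:rem} and \eqref{eq:ak}, we have $|q_k|\le C\lambda^{1/2}N(1+|\nu_k|)^{7/2}$. By \eqref{eq:wk} and \eqref{eq:kstar}, the terms of \eqref{eq:kirchhoff} with $k\neq k_b$ sum to
\[
O(\nu_*\lambda^{1/2}N)=o(\kappa_*N).
\]
For the other terms, $q_{k_b}=-\kappa_{k_b}p_{k_b}+O(1)$. Therefore
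\[
\sum_{b\in\B}L_b\,\frac{\kappa_{k_b}}{\kappa_*}\,\frac{p_{k_b}\overline{w_{k_b}}}{N}\longrightarrow0.
\]
The weights $L_b\kappa_{k_b}/\kappa_*$ are positive and bounded, and their sum is at least $\min_bL_b$. This contradicts the last assertion of Lemma~\ref{lem:w}. Proposition~\ref{prop:trace} is proved. \qed

\section{High-frequency observability}\label{sec:hf}

\begin{proposition}\label{prop:hf}
Let $\omega$ satisfy \CCC\ and let $T>0$. There is no sequence $u_{0,n}\rightharpoonup0$ with $\|u_{0,n}\|_{L^2}=1$ such that $u_n=e^{-itH_{\A,V}}u_{0,n}$ tends to $0$ in $L^2((0,T)\times\omega)$.
\end{proposition}

\subsection{Defect measures}\label{sec:measure}

Consider first any normalized sequence $u_{0,n}\rightharpoonup0$. Since $u_n(t)\rightharpoonup0$ for each $t$, a compact operator applied to $u_n$ tends to $0$ in $L^2$ on bounded time intervals.

We apply Lemma~\ref{lem:defect} in local gauges where $\A=0$. After extraction, we obtain a microlocal defect measure $\mu$ on $\R\times S^\circ\times\mathbb S^1$, with variables $(t,z,\zeta)$, such that
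\begin{equation}\label{eq:inv}
\zeta\cdot\nabla_z\mu=0.
\end{equation}
The restriction of $\mu$ to any Borel set of directions also satisfies \eqref{eq:inv}.

Fix a periodic direction, with singular graph $\G$, and let $\vartheta\in C_c^\infty(\R)$ be real. We have $(i\p_t-H_{\A,V})(\vartheta u_n)=i\vartheta'u_n$. Take the Fourier transform in $t$, apply Proposition~\ref{prop:edge} at each frequency, and use Plancherel's theorem. This gives
\[
\|\vartheta u_n\|_{L^2(\R\times\G^\delta)}\le C\delta^{1/16}\|\vartheta\|_{H^1}.
\]
Since $\Sigma\subset\G$, no mass is lost at the singularities. Hence
\begin{equation}\label{eq:mass}
\int\vartheta(t)^2\,d\mu=\int\vartheta^2\,dt,\qquad\mu\big(\R\times(\G\setminus\Sigma)\times\mathbb S^1\big)=0.
\end{equation}
The second identity holds for the singular graph of every periodic direction.

Assume from now on that $u_n\to0$ in $L^2((0,T)\times\omega)$, and restrict $\mu$ to $0<t<T$. Then $\mu$ vanishes over $\omega$. We shall prove that $\mu=0$, which contradicts \eqref{eq:mass}.

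\subsection{Non-periodic directions}

Let $\zeta$ be a non-periodic direction and $z\in S^\circ$. There is no saddle connection in this direction. So at least one of the two half-orbits of $z$ avoids $\Sigma$. It is dense, and therefore enters $\omega$. By \eqref{eq:inv}, no point $(t,z,\zeta)$ belongs to the support of $\mu$.

Thus $\mu$ is carried by the countably many periodic directions. In view of \eqref{eq:mass}, it remains to prove that
\begin{equation}\label{eq:goal}
\mu\big((0,T)\times\mathcal C\times\{\pm\zeta_0\}\big)=0
\end{equation}
for each cylinder $\mathcal C$, where $\zeta_0$ is its direction.

\subsection{The interior of a cylinder}

We may take $\zeta_0=(1,0)$ and $\mathcal C=\T_L\times(0,h)$, where $\T_L=\R/L\Z$. We work in the gauge of Section~\ref{sec:sep}, so that functions are quasi-periodic in $x$. By \CCC\ and \eqref{eq:inv}, there is an open interval $I\Subset(0,h)$ such that
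\begin{equation}\label{eq:band}
\mu\big((0,T)\times\T_L\times\overline I\times\{\pm\zeta_0\}\big)=0.
\end{equation}
Fix open intervals $I\subset J\Subset(0,h)$ and $I_t\Subset(0,T)$. Put $Q=I_t\times J$ and $Q_0=I_t\times I$, and let $Q_1\Subset Q$ be open.

Take $\chi\in C_c^\infty(0,h)$ equal to $1$ near $\overline J$. Let $\psi_\varepsilon(\xi,\eta)\in[0,1]$ be a smooth symbol supported in $\{|\eta|\le\varepsilon|\xi|\}$. We require it to be homogeneous of degree $0$ at infinity, and equal to $1$ at infinity in the directions $\pm\zeta_0$. Set
\[
v_n=\psi_\varepsilon(D)(\chi u_n).
\]
We claim that, for $y\in J$,
\[
(i\p_t+\Delta-V)v_n=r_n,\qquad r_n\to0\ \text{ in }L^2(Q\times\T_L).
\]
Indeed, $\psi_\varepsilon(D)[\Delta,\chi]$ is smoothing on $\{y\in J\}$, because the supports are disjoint. The commutator of $\psi_\varepsilon(D)$ with a compactly supported continuous function is compact, by uniform approximation with smooth functions.

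Let $\overline V(y)$ be the mean of $V$ in $x$. Write
\[
v_n=\sum_ke^{ikx-ik^2t}w_{n,k}(t,y),\qquad(V-\overline V)v_n+r_n=\sum_ke^{ikx-ik^2t}f_{n,k}(t,y).
\]
Then $(i\p_t+\p_y^2-\overline V)w_{n,k}=f_{n,k}$ on $Q$. Moreover,
\begin{equation}\label{eq:bounded}
\limsup_n\sum_k\big(\|w_{n,k}\|_{L^2(Q)}^2+\|f_{n,k}\|_{L^2(Q)}^2\big)\le C,
\end{equation}
with $C$ independent of $\varepsilon$.

\begin{lemma}\label{lem:osc}
For fixed $\varepsilon$, we have $\sum_k\|f_{n,k}\|_{H^{-2}(Q)}^2\to0$.
\end{lemma}

\begin{proof}
The contribution of $r_n$ tends to $0$. The function $V-\overline V$ is a uniform limit of finite sums of terms $V_m(y)e^{imx}$, with $V_m$ smooth and $m\in\frac{2\pi}L\Z\setminus\{0\}$. So it is enough to treat the contribution of one such term. It equals
\[
g_{n,k}=V_me^{i\tau_kt}w_{n,k-m},\qquad\tau_k=k^2-(k-m)^2.
\]
Pair $g_{n,k}$ with an element of $H_0^2(Q)$ and integrate by parts in $t$. Replace $\p_tw_{n,k-m}$ using its equation, and integrate by parts twice in $y$. For $\tau_k\ne0$ this gives
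\[
\|g_{n,k}\|_{H^{-2}(Q)}\le\frac{C_m}{|\tau_k|}\big(\|w_{n,k-m}\|_{L^2(Q)}+\|f_{n,k-m}\|_{L^2(Q)}\big).
\]
Since $|\tau_k|\to\infty$ as $|k|\to\infty$, the sum over large $|k|$ is small by \eqref{eq:bounded}. For fixed $k$, the cutoff $\psi_\varepsilon$ bounds the frequency in $y$. Hence $w_{n,k}\to0$ in $L^2(Q)$ by compactness.
\end{proof}

Apply Lemma~\ref{lem:1d} to each $w_{n,k}$, sum over $k$, and let $n\to\infty$. For every $\delta>0$ we obtain
\[
\int_{Q_1\times\T_L\times\mathbb S^1}\psi_\varepsilon^2\,d\mu\le C\delta+C_\delta\int_{\overline{Q_0}\times\T_L\times\mathbb S^1}\psi_\varepsilon^2\,d\mu,
\]
where $\psi_\varepsilon$ now stands for its principal symbol. The constants do not depend on $\varepsilon$. By \eqref{eq:band}, the last integral tends to $0$ with $\varepsilon$. Letting then $\delta\to0$, we find
\[
\mu(Q_1\times\T_L\times\{\pm\zeta_0\})=0.
\]
The sets $Q_1$ exhaust $(0,T)\times(0,h)$, so \eqref{eq:goal} holds. This proves Proposition~\ref{prop:hf}. \qed

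\section{From the high-frequency estimate to the main results}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the compactness and uniqueness argument of \cite{BLR92}. Let $\mathcal N_T$ be the closed space of data whose solution vanishes on $(0,T)\times\omega$. By Proposition~\ref{prop:hf}, it contains no infinite orthonormal sequence. So it has finite dimension for every $T>0$.

These spaces decrease as $T$ grows. Given $T$, they are therefore equal to a fixed space $\mathcal N$ on some open subinterval of $(0,T)$. Since $e^{-isH_{\A,V}}\mathcal N_{T'}\subset\mathcal N_{T'-s}$, the space $\mathcal N$ is invariant under the group for small $s>0$. If $\mathcal N\neq\{0\}$, it contains an eigenfunction of $H_{\A,V}$ vanishing on $\omega$. This contradicts elliptic unique continuation on the connected set $S^\circ$ \cite[Theorem~17.2.6]{Hor}. Hence $\mathcal N_T=\{0\}$.

If \eqref{eq:obs} failed, there would be normalized data whose solutions tend to $0$ in $L^2((0,T)\times\omega)$. Any weak limit of these data lies in $\mathcal N_T$, and is thus zero. This contradicts Proposition~\ref{prop:hf}. \qed

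\subsection{Proof of Theorem~\ref{thm:ql}}

Apply Section~\ref{sec:measure} with $u_{0,n}=\phi_n$. Then $\mu=dt\otimes\mu_0$. By \eqref{eq:mass}, $\mu_0$ is a probability measure on $S^\circ\times\mathbb S^1$, and its projection to $S$ is the quantum limit.

Disintegrate the part of $\mu_0$ carried by non-periodic directions with respect to $\zeta$. Almost every conditional measure satisfies \eqref{eq:inv}. Its restriction to a leaf ending at $\Sigma$ is a finite multiple of arc length. Such a leaf has infinite length, so this restriction is zero. The conditional measure is thus invariant under the directional flow, and it is a multiple of the area by unique ergodicity. This part gives the constant $c$.

The part of $\mu_0$ carried by a periodic direction lives on the cylinders of that direction, by \eqref{eq:mass}. In each cylinder it is invariant under translations in $x$. By Lemma~\ref{lem:ode}(i) and (ii), the integrals $\int|\phi_n(x,y)|^2dx$ are bounded, uniformly in $n$ and locally uniformly in $y\in(0,h)$. Hence this part has a density $\rho_{\mathcal C}(y)$ in each cylinder. \qed

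\subsection{Proof of Corollary~\ref{cor:polygon}}

Extend $V$ to the unfolding $S$ by even reflection. Odd reflection identifies $H_0^1(\Omega)$, and even reflection identifies $H^1(\Omega)$, with a symmetry subspace of $H^1(S)$. Both identifications preserve the $L^2$ norm and the quadratic form, up to a common factor. Solutions and eigenfunctions on $\Omega$ therefore extend to solutions and eigenfunctions of $H_{0,V}$ on $S$. We conclude by Theorems~\ref{thm:main} and~\ref{thm:ql}. \qed

\section{Optimality}

We prove Theorem~\ref{thm:optimal}. There are countably many cylinders, so we may fix one, $\mathcal C$, which is not dense. We take it horizontal, with core curve $\gamma_0$, circumference $L$ and height $h$. Adding a constant to $V$, we assume $V\ge0$.

\subsection{The limit problem}

The curve $\gamma_0$ is simple and has a nonzero period, so its homology class is primitive. Thus
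\[
\J_0=\Big\{[\A]\in\J:\int_{\gamma_0}\A\in2\pi\Z\Big\}
\]
is a connected subtorus of $\J$. For $[\A]\in\J_0$, we work in $\mathcal C$ in a periodic gauge where $\A=0$. Let $D_x$ be the horizontal component of $\frac1i\nabla-\A$. It is symmetric on $H^1_\A$. Put
\[
\mathcal Z=\{v\in H^1_\A:D_xv=0\}.
\]

\begin{lemma}\label{lem:wall}
For almost every $[\A]\in\J_0$, the restrictions to $\mathcal C$ of the elements of $\mathcal Z$ are exactly the functions $v(y)$ with $v\in H_0^1(0,h)$.
\end{lemma}

\begin{proof}
Such functions, extended by zero, belong to $\mathcal Z$. Conversely, an element $v\in\mathcal Z$ has only the mode $k=0$ in each horizontal cylinder. Suppose that its trace on a boundary circle of $\mathcal C$ is nonzero, and let $\G_0$ be the component containing this circle. The traces of $v$ match along the edges. Extending them vertically, we get a nonzero solution of $d\pi=i\A\pi$ on the connected set $U^\circ$. Hence all periods of $\A$ on $U^\circ$ lie in $2\pi\Z$.

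This condition defines a null subset of $\J_0$, provided that some loop in $U^\circ$ is independent of $\gamma_0$ in $H_1(S^\circ;\Q)$. We check this in two cases.

If $\Sigma$ has at least two points, take a small loop around a vertex of $\G_0$. Its class is nonzero, and its period for $dx$ vanishes, unlike that of $\gamma_0$.

If $\Sigma$ is a single point, then $S$ has genus $g\ge2$, since $\mathcal C$ is not dense. In this case $U$ is the complement of the core curves of the horizontal cylinders. The image of $H_1(U;\Q)$ in $H_1(S;\Q)$ is the symplectic orthogonal of an isotropic subspace. Its dimension is thus at least $g\ge2$.
\end{proof}

\subsection{A large drift limit}

Fix $\A$ as in Lemma~\ref{lem:wall}. Let $v_0(y)$ be a Dirichlet eigenfunction of $-\p_y^2+\overline V$ on $(0,h)$, with eigenvalue $E$. We extend it by zero and normalize it in $L^2(S)$.

Let $\mathfrak h$ be the form of $H_{\A,V}$. For $k\in\mathbb C$, let $P_k$ be the operator associated with the form $\mathfrak h(v,w)+2k\langle D_xv,w\rangle$ on $H^1_\A$. This is a holomorphic family with compact resolvent, and
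\begin{equation}\label{eq:Pk}
P_k=H_{\A-k\,dx,V}-k^2\qquad(k\in\R).
\end{equation}
Put $z_0=-1+i$. For $k=re^{i\varphi}$ with $0\le\varphi\le\pi/2$, we have
\begin{equation}\label{eq:coercive}
-\Im\big(e^{-i\varphi}\langle(P_k-z_0)v,v\rangle\big)=\sin\varphi\ \mathfrak h(v,v)+(\sin\varphi+\cos\varphi)\|v\|^2.
\end{equation}
So $R_k=(P_k-z_0)^{-1}$ is holomorphic near this closed quadrant, and $\|R_k\|\le1$ in it.

\begin{proposition}\label{prop:zeno}
As $R\to\infty$,
\[
\frac1R\int_R^{2R}\|(E-z_0)R_kv_0-v_0\|_{L^2}^2\,dk\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Fix $\varphi\in(0,\pi/2)$ and let $r\to\infty$. By \eqref{eq:coercive}, $R_kv_0$ is bounded in $H^1_\A$. Let $v$ be a weak limit. Dividing the equation by $k$ shows that $v\in\mathcal Z$. Testing it against $w\in\mathcal Z$ removes the drift, and gives
\[
\mathfrak h(v,w)-z_0\langle v,w\rangle=\langle v_0,w\rangle\qquad\forall w\in\mathcal Z.
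\]
This problem is coercive. By Lemma~\ref{lem:wall}, its solution is $G_\infty v_0$, where $G_\infty=(E-z_0)^{-1}$. Therefore the bounded holomorphic function $G(k)=\langle R_kv_0,v_0\rangle$ tends to $G_\infty$ along each interior ray.

Apply Cauchy's theorem in the region $R\le|k|\le2R$, $0\le\arg k\le\pi/4$. By dominated convergence on the three sides that are not real,
\[
\frac1R\int_R^{2R}G(k)\,dk\longrightarrow G_\infty.
\]
For real $k$, the operator $P_k$ is self-adjoint. Since $\Im z_0=1$, we get $\|R_kv_0\|^2=\Im G(k)$. Hence
\[
\|R_kv_0-G_\infty v_0\|^2=\Im G(k)-2\Re\big(G(k)\overline{G_\infty}\big)+|G_\infty|^2.
\]
The mean of the right side tends to $\Im G_\infty-|G_\infty|^2=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:optimal}}

Define the gauge-invariant quantity
\[
\delta(\A)=\min\Big(1,\ \inf_{\|v\|=1,\ E'\in\R}\big(\|(H_{\A,V}-E')v\|_{L^2(S)}+\|v\|_{L^2(S\setminus\mathcal C)}\big)\Big).
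\]
It is a Borel function on $\J$. To see this, let $\A$ vary in a finite-dimensional space of forms representing $H^1(S^\circ;\R)$. The quantity $\langle(H_{\A,V}+1)^{-1}g,g\rangle$ is a supremum, over $C_c^\infty(S^\circ)$, of continuous functions of $\A$. So the resolvent is measurable in $\A$. The infimum can then be taken over rational $E'$ and over the normalized images under this resolvent of a countable dense set.

The function $v_k=(E-z_0)R_kv_0$ satisfies $(P_k-E)v_k=(E-z_0)(v_0-v_k)$. By \eqref{eq:Pk}, it follows that $\delta(\A-k\,dx)\le C\|v_k-v_0\|_{L^2}$ for real $k$. Proposition~\ref{prop:zeno} and dominated convergence give
\[
\frac1R\int_R^{2R}\int_{\J_0}\delta(\A-k\,dx)\,d\A\,dk\longrightarrow0.
\]
The inner integral is periodic in $k$, with period $2\pi/L$. Its mean over a period is the Haar integral of $\delta$ over $\J$. Hence $\delta=0$ almost everywhere, which is the first assertion of the theorem.

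For the equivalence, (iii) implies (ii) by Theorem~\ref{thm:main}, and (ii) implies (i). If (iii) fails, then $\omega$ misses a cylinder $\mathcal C$, which cannot be dense. The corresponding quasimodes satisfy
\[
\|e^{-itH_{\A,V}}v_n-e^{-itE_n}v_n\|_{L^2}\le|t|\,\|(H_{\A,V}-E_n)v_n\|_{L^2}\to0.
\]
They violate \eqref{eq:obs} for every $T$. \qed

\appendix

\section{Periods of the singular graph}\label{app:rat}

We use the following result of M\"oller \cite[\S2]{Mol06}.

\begin{theorem}\label{thm:moller}
Let $S$ be a Veech surface, and let $W\subset H^1(S;\R)$ be the plane spanned by $[dx]$ and $[dy]$. There is a totally real number field $K$ such that $W$ has a basis in $H^1(S;K)$ and the following holds. For each embedding $\sigma:K\to\R$, the conjugate plane $W^\sigma$ is stable under the Hodge star of every surface in the $GL_2^+(\R)$-orbit of $S$.
\end{theorem}

The next proof stretches the horizontal cylinders, a degeneration that is standard in the study of Teichm\"uller curves.

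\begin{proof}[Proof of Lemma~\ref{lem:rat}]
The restriction of $W$ to $H_1(\G_0)$ has rank one. So $W$ has a basis $\xi,\eta\in H^1(S;K)$ such that, on $H_1(\G_0)$, the class $\eta$ vanishes and $\xi$ is a nonzero multiple of $[dx]$.

Suppose that the lemma fails for some $\gamma$. Then there is a $\Q$-linear form $\ell:K\to\Q$ which vanishes on every $\xi(b)$, $b\in\B$, but not on $\xi(\gamma)$. Write $\ell=\sum_\sigma c_\sigma\sigma$ with $c_\sigma\in\R$.

Let $S_t$ be the surface $S$ stretched vertically by a factor $t\ge1$. The stretch is $t$-quasiconformal. So the Hodge norm of $\eta^\sigma$ on $S_t$ lies between $ct^{-1/2}$ and $Ct^{1/2}$. By Theorem~\ref{thm:moller}, we have $*\eta^\sigma=\alpha_\sigma\xi^\sigma+\beta_\sigma\eta^\sigma$ with real coefficients depending on $t$. Since
\[
\|\eta^\sigma\|^2=\alpha_\sigma\int_S\eta^\sigma\wedge\xi^\sigma,
\]
we get $|\alpha_\sigma|\ge c/t$. Using harmonic representatives, define the holomorphic form
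\[
\varpi_t=\sum_\sigma\frac{c_\sigma}{i\alpha_\sigma}\,(\eta^\sigma+i*\eta^\sigma)\quad\text{on }S_t.
\]
It satisfies $\|\varpi_t\|_{L^2}\le Ct^{3/2}$. Its periods on $H_1(\G_0;\Z)$ are the numbers $\ell(\xi(\cdot))$. They are real and independent of $t$, and they vanish on each $b\in\B$.

For large $t$, the neighborhood $U_1=\{y\le1\}$ of $\G_0$ in $S_t$ is a flat surface independent of $t$. On the half-cylinder attached to $b$, use a holomorphic coordinate $s$ with $|s|=e^{-2\pi y/L_b}$. There $\varpi_t=d\big(\sum_ja_{b,j}s^j\big)$, because the period on $b$ vanishes.

Let $\varpi'$ be a real closed form on $U_1$ which has the same periods as $\varpi_t$ and vanishes near $\p U_1$. Write $\varpi_t=\varpi'+dF$ on $U_1$, and put $r_b=e^{-2\pi/L_b}$. Stokes' formula gives
\[
\frac i2\int_{U_1}\varpi_t\wedge\overline{\varpi_t}=\frac i2\int_{\p U_1}F\,d\overline F=-\pi\sum_{b,j}j|a_{b,j}|^2r_b^{2j}\le\pi\sum_b\sum_{j<0}|j|\,|a_{b,j}|^2r_b^{2j}.
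\]
The modes with $j<0$ grow exponentially along half-cylinders of height at least $ct$. By orthogonality, the last sum is therefore at most $Ce^{-ct}\|\varpi_t\|_{L^2}^2$, which tends to $0$.

Thus $\varpi_t\to0$ in $L^2(U_1)$. Since these forms are holomorphic, the convergence is uniform near $\G_0$. This contradicts $\int_\gamma\varpi_t=\ell(\xi(\gamma))\neq0$.
\end{proof}

\section{Defect measures and a one-dimensional estimate}

The first lemma is classical, see \cite{Ger91,DGL06}.

\begin{lemma}\label{lem:defect}
Let $I$ be a bounded interval and let $O\subset\R^d$ be open. Suppose that $w_n\rightharpoonup0$ in $L^2(I\times O)$ and that $(i\p_t+\Delta)w_n$ is bounded in $L^2(I\times O)$. After extraction, there is a positive Radon measure $\mu$ on $I\times O\times\mathbb S^{d-1}$ such that
\[
\int\langle B(t)w_n,w_n\rangle\,dt\longrightarrow\int a\,d\mu
\]
for every smooth compactly supported family $B(t)$ of classical pseudodifferential operators of order $0$ on $O$, with principal symbol $a$. Moreover $\zeta\cdot\nabla_z\mu=0$.
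\end{lemma}

\begin{proof}
By the Aubin--Lions lemma, $w_n\to0$ in $L^2_{\rm loc}(I;H^{-1}_{\rm loc})$. So operators of order $-1$ do not contribute in the limit, and $\mu$ is constructed as in \cite{Ger91}.

Take $B(t)$ of order $-1$, with principal symbol $a(t,z,\zeta/|\zeta|)/|\zeta|$, and integrate $\frac d{dt}\langle Bw_n,w_n\rangle$ over $I$. The terms containing $\p_tB$ or the source tend to $0$. The commutator with $\Delta$ has order $0$, and its principal symbol is a constant multiple of $\zeta\cdot\nabla_za$ on the unit sphere. Hence $\int\zeta\cdot\nabla_za\,d\mu=0$.
\end{proof}

\begin{lemma}\label{lem:1d}
Let $I_t$ and $I\subset J$ be nonempty bounded open intervals, and let $\overline V\in C^0(\overline J)$. Put $Q=I_t\times J$ and $Q_0=I_t\times I$, and let $Q_1\Subset Q$. For every $\delta>0$ there is $C_\delta$ such that
\[
\|w\|_{L^2(Q_1)}^2\le\delta\big(\|w\|_{L^2(Q)}^2+\|f\|_{L^2(Q)}^2\big)+C_\delta\big(\|w\|_{L^2(Q_0)}^2+\|f\|_{H^{-2}(Q)}^2\big)
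\]
whenever $w,f\in L^2(Q)$ and $(i\p_t+\p_y^2-\overline V)w=f$ in $Q$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $w_n$ and $f_n$, bounded in $L^2(Q)$, with
\[
\|w_n\|_{L^2(Q_1)}=1,\qquad w_n\to0\ \text{in }L^2(Q_0),\qquad f_n\to0\ \text{in }H^{-2}(Q).
\]
A weak limit $w$ of $w_n$ solves the homogeneous equation and vanishes on $Q_0$.

We show that $w=0$ by Holmgren's method. For $\varphi\in C_c^\infty(I_t)$, put $W_\varphi(y)=\int w\varphi\,dt$. Then
\[
W_\varphi''-\overline VW_\varphi=iW_{\varphi'}\ \text{ on }J,\qquad W_\varphi=0\ \text{ on }I.
\]
Thus $W_\varphi$ is the image of $W_{\varphi'}$ under a Volterra operator whose kernel is $O(|y-y'|)$. Iterating $j$ times, we get
\[
\|W_\varphi\|_{L^2(J)}\le\frac{C^j}{(2j-1)!}\,\|\varphi^{(j)}\|_{L^2}\|w\|_{L^2(Q)}.
\]
The right side tends to $0$ when $\varphi$ belongs to the Gevrey class of order $3/2$. Such test functions are dense, so $w=0$.

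Lemma~\ref{lem:defect} now applies with $d=1$. The defect measure is invariant under translations in $y$ and vanishes over $Q_0$. It is therefore zero, and $w_n\to0$ in $L^2(Q_1)$. This is a contradiction.
\end{proof}

\begin{thebibliography}{BHN05}

\bibitem[AM14]{AM14} N. Anantharaman and F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014).

\bibitem[BLR92]{BLR92} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

\bibitem[BHN05]{BHN05} H. Berestycki, F. Hamel and N. Nadirashvili, \emph{Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena}, Comm. Math. Phys. 253 (2005).

\bibitem[BS04]{BS04} E. Bogomolny and C. Schmit, \emph{Structure of wave functions of pseudointegrable billiards}, Phys. Rev. Lett. 92 (2004).

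\bibitem[BZh25]{BZ25} N. Burq and H. Zhu, \emph{Observability of Schr\"odinger propagators on tori in rough settings}, arXiv:2509.23965.

\bibitem[BZ05]{BZ05} N. Burq and M. Zworski, \emph{Bouncing ball modes and quantum chaos}, SIAM Rev. 47 (2005).

\bibitem[BZ12]{BZ12} N. Burq and M. Zworski, \emph{Control for Schr\"odinger operators on tori}, Math. Res. Lett. 19 (2012).

\bibitem[CGM20]{CGM20} M. Ceki\'c, B. Georgiev and M. Mukherjee, \emph{Polyhedral billiards, eigenfunction concentration and almost periodic control}, Comm. Math. Phys. 377 (2020).

\bibitem[DGL06]{DGL06} B. Dehman, P. G\'erard and G. Lebeau, \emph{Stabilization and control for the nonlinear Schr\"odinger equation on a compact surface}, Math. Z. 254 (2006).

\bibitem[EI05]{EI05} P. Exner and T. Ichinose, \emph{A product formula related to quantum Zeno dynamics}, Ann. Henri Poincar\'e 6 (2005).

\bibitem[FU18]{FU18} O. Friedland and H. Uebersch\"ar, \emph{Superscarred quasimodes on flat surfaces with conical singularities}, preprint (2018).

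\bibitem[G\'er91]{Ger91} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem[GJ00]{GJ00} E. Gutkin and C. Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000).

\bibitem[HHM09]{HHM09} A. Hassell, L. Hillairet and J. Marzuola, \emph{Eigenfunction concentration for polygonal billiards}, Comm. Partial Differential Equations 34 (2009).

\bibitem[H\"or]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators}, vols. I and III, Springer.

\bibitem[Jaf90]{Jaf90} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. 47 (1990).

\bibitem[Jak97]{Jak97} D. Jakobson, \emph{Quantum limits on flat tori}, Ann. of Math. 145 (1997).

\bibitem[LNS25]{LNS25} K. Le Balc'h, J. Niu and C. Sun, \emph{Geometric condition for the observability of electromagnetic Schr\"odinger operators on $\T^2$}, arXiv:2506.24049.

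\bibitem[Leb92]{Leb92} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992).

\bibitem[MR12]{MR12} J. Marklof and Z. Rudnick, \emph{Almost all eigenfunctions of a rational polygon are uniformly distributed}, J. Spectr. Theory 2 (2012).

\bibitem[MT02]{MT02} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat structures}, Handbook of dynamical systems, vol. 1A, North-Holland, 2002.

\bibitem[McM03]{McM03} C. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

\bibitem[M\"ol06]{Mol06} M. M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Vee89]{Vee89} W. A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem[Vee92]{Vee92} W. A. Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. 2 (1992).

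\end{thebibliography}

\end{document}
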